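\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{defn}[lem]{Definition}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\newcommand{\ddbar}{i\partial\overline{\partial}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\s}{\mathbf{s}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Ca}{\mathrm{Ca}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Obar}{\overline{\mathcal{O}}}

\title{The Calabi flow on blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that if the Calabi flow on a compact K\"ahler manifold exists
  for all time with bounded curvature and diameter, then so does the
  flow on its blowup at any point, starting from a glued metric with
  small exceptional divisor. No stability assumption is made, and the
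  limit is an extremal metric for a possibly different complex
  structure. It follows that every iterated point blowup of an extremal
  manifold, and every compact K\"ahler surface, carries K\"ahler metrics
  whose Calabi flow converges modulo diffeomorphisms to an extremal
  metric.
\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a compact connected K\"ahler manifold of dimension
$m\geqslant 2$. The Calabi flow
\begin{equation}\label{eq:flow}
  \frac{\partial\omega}{\partial t} = \ddbar\,\s(\omega),
\end{equation}
where $\s$ is the scalar curvature, was proposed in~\cite{Cal82} as a
way of finding extremal metrics. Many manifolds have no extremal metric,
and Donaldson~\cite{Don04} gave a conjectural description of what the
flow does in general. Modulo diffeomorphisms it should converge to an
extremal metric, possibly for a different complex structure, unless
singularities form in the limit. Let us call a solution of
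\eqref{eq:flow} \emph{tame} if it exists for all $t\geqslant 0$, and its
curvature and diameter are bounded independently of $t$. As we recall in
Section~\ref{sec:tame}, the tame solutions are exactly those which have
a smooth limit modulo diffeomorphisms.

On Riemann surfaces every solution is tame, by
Chru\'sciel~\cite{Chr91}. In higher dimensions the known tame solutions
mostly have a large symmetry group, as in Chen-He~\cite{CH10}, or start
close to their limit, as in Chen-He~\cite{CH08},
Tosatti-Weinkove~\cite{TW07}, Huang-Zheng~\cite{HZ12} and
Chen-Sun~\cite{CS14}. Some restriction on the initial metric is needed,
since a finite time singularity on $\mathbf{P}^{10}$ is constructed in
the recent preprint~\cite{OAI26}.

The question that we answer in this paper is whether tameness survives
blowing up. Given a K\"ahler metric $\omega$ and a point $p\in M$, one
can glue in a small copy of the Burns-Simanca metric at $p$. This gives
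a metric $\omega_\epsilon$ on $\Bl_pM$ in the class
\[ \pi^*[\omega]-\epsilon^2[E], \]
where $\pi$ is the blowdown map and $E$ is the exceptional divisor. The
formula is \eqref{eq:omegaeps} below. When $\omega$ is extremal, the
existence of extremal metrics in this class has been studied by
Arezzo-Pacard~\cite{AP06,AP09}, Arezzo-Pacard-Singer~\cite{APS11},
Sz\'ekelyhidi~\cite{Sze12,Sze15} and Dervan-Sektnan~\cite{DS21}, and it
depends on a stability condition for the point $p$. Our main result says
that for the flow there is no obstruction. We call $M'=(M,J')$ a
\emph{degeneration} of $(M,J)$ if $f_i^*J\to J'$ smoothly for some
diffeomorphisms $f_i$.

\begin{thm}\label{thm:main}
  Suppose that the Calabi flow starting at $(M,\omega)$ is tame. There
  is an $\epsilon_0>0$ such that for every $p\in M$ and
  $\epsilon\in(0,\epsilon_0)$ the Calabi flow starting at
  $(\Bl_pM,\omega_\epsilon)$ is tame. It converges modulo
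  diffeomorphisms to an extremal metric on $\Bl_qM'$, where $M'$ is a
  degeneration of $M$ and $q\in M'$. The Calabi energy of the limit is
  the infimum of the Calabi energy on
  $\pi^*[\omega]-\epsilon^2[E]$.

  If $[\omega]$ contains an extremal metric, then we can take $M'=M$,
  with $q$ in the closure of the orbit $\Aut_0(M)\cdot p$.
\end{thm}

The theorem applies in particular when $\omega$ itself is extremal. Even
this case does not follow from the local stability results
in~\cite{CH08,HZ12,CS14}. These need an extremal metric to start with,
and they apply in a neighborhood of it whose size is not controlled as
$\epsilon\to0$. In addition $q$ need not be near $p$.

The hypothesis and the conclusion of Theorem~\ref{thm:main} are the
same, so the theorem can be iterated. This leads to the following, in
which the points that are blown up are arbitrary and may be infinitely
near.

\begin{thm}\label{thm:iterate}
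  Suppose that $X$ is one of the following.
  \begin{enumerate}
  \item A manifold obtained from a compact extremal K\"ahler manifold by
    a finite sequence of point blowups.
  \item A compact K\"ahler surface.
  \end{enumerate}
  Then some K\"ahler class on $X$ contains a non-empty open set of
  metrics whose Calabi flows are tame. These flows all converge, modulo
  diffeomorphisms, to the same extremal metric on a degeneration of $X$.
\end{thm}

This covers the surfaces of Levine~\cite{Lev85}, which have no extremal
metric in any class, so that the complex structure has to jump in the
limit. Part (2) strengthens the result of Shu~\cite{Shu09} that every
K\"ahler surface is deformation equivalent to an extremal one. We also
note that tameness is the hypothesis under which
Chen-Sun-Wang~\cite{CSW18} relate the Calabi flow on a polarized
manifold to K-stability. Our results concern particular classes and
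initial metrics, and they do not prove Donaldson's conjectures in
general. The restrictions are discussed in Section~\ref{sec:limits}.

In Section~\ref{sec:tame} we show that the limit of a tame flow attracts
all nearby metrics in the given K\"ahler class, uniformly. In
Section~\ref{sec:gluing} we prove a gluing result on a fixed time
interval, Theorem~\ref{thm:gluing}, whose conclusion allows it to be
applied again on the next interval. Theorem~\ref{thm:main} is deduced
from these two results in Section~\ref{sec:statement}. In
Section~\ref{sec:appl} we prove Theorem~\ref{thm:iterate}, and we
determine when the flow on the blowup of a constant scalar curvature
(cscK) manifold converges to a cscK metric.

\section{Tame flows}\label{sec:tame}
The aim of this section is Proposition~\ref{prop:trap}. The strategy of
proving stability by a \L ojasiewicz inequality, and then deducing
uniqueness of the limit from the geometry of the space of K\"ahler
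metrics, is due to Chen-Sun~\cite{CS14}; see also~\cite{CSW18}. We need
extremal limits and arbitrary K\"ahler classes, so we give the proofs.

\subsection{Background}
A K\"ahler structure is a smooth pair $x=(J,\omega)$, and we write $x(t)$
for its Calabi flow. Unless a norm is specified, $x_i\to x$ means smooth
convergence after pulling back by diffeomorphisms. The Calabi energy is
$\Ca=\int(\s-\overline{\s})^2\omega^m$, and along the flow
\begin{equation}\label{eq:dCa}
  \frac{d}{dt}\Ca=-2\Vert\D\s\Vert_{L^2}^2,\qquad
  \D=\overline{\partial}\nabla^{1,0}.
\end{equation}
The metric is extremal if $\D\s=0$, and then the flow moves it by
automorphisms.

We say that a K\"ahler structure is \emph{$\Lambda$-bounded} if
$|\nabla^j\mathrm{Rm}|\leqslant\Lambda$ for $j\leqslant20$, the diameter
is at most $\Lambda$, and the injectivity radius is at least
$\Lambda^{-1}$. A flow is $\Lambda$-bounded if each time slice is. We
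also fix $K=30$. These numbers of derivatives are far from optimal. We
will use the following known facts.

\begin{itemize}
\item[(F1)] Suppose that $x(t)$ exists on $[0,T]$. Then the flows of all
  K\"ahler structures in a $C^K$-neighborhood of $x$ exist on $[0,T]$ and
  are $\Lambda$-bounded for a fixed $\Lambda$. If $x_i\to x$ in $C^K$,
  or in $C^\infty$, then the flows converge in $C^{20}$, or in
  $C^\infty$, respectively. This is the standard theory of the
  quasilinear parabolic equation for the potential, see~\cite{CH08}.
\item[(F2)] A curvature bound on a time interval gives bounds for all
  derivatives of the curvature away from the initial time, see
  Streets~\cite{Str13}. Since the volume is constant, it follows that
  along a tame flow every sequence $x(t_i)$ has a convergent
  subsequence.
\item[(F3)] Let $d$ be the Mabuchi distance on a K\"ahler class, and
  $\mathcal{M}$ the K-energy. By Chen~\cite{Che09},
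  \[ \mathcal{M}(\omega)-\mathcal{M}(\omega')\leqslant
     d(\omega,\omega')\,\Ca(\omega)^{1/2}. \]
  The distance between two solutions of \eqref{eq:flow} is
  non-increasing. This goes back to Calabi-Chen~\cite{CC02}, and for
  this form of it see \cite{Str16,BDL17}. By Darvas~\cite{Dar15} we can
  write $\omega'=\omega+\ddbar\phi$ with
  $\int\phi^2(\omega^m+\omega'^m)\leqslant Cd(\omega,\omega')^2$, where
  $C$ depends only on the class.
\item[(F4)] Two extremal metrics in the same class differ by an element
  of $\Aut_0(M)$, see Berman-Berndtsson~\cite{BB17}.
\end{itemize}

For the rest of this section we fix $(M,J)$ and a K\"ahler class
$\mathfrak{c}$, and we let $e_0$ be the infimum of $\Ca$ on
$\mathfrak{c}$. Let $\mathcal{O}$ be the set of all pullbacks by
diffeomorphisms of pairs $(J,\omega)$ with $\omega\in\mathfrak{c}$, and
let $\Obar$ be its $C^\infty$-closure in the space of K\"ahler
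structures. By (F1) the set $\Obar$ is preserved by the flow, and
$\Ca\geqslant e_0$ on $\Obar$.

\begin{defn}
  A minimizer is an element $y\in\Obar$ with $\Ca(y)=e_0$.
\end{defn}

By \eqref{eq:dCa} a minimizer is extremal. The next lemma is known, see
He~\cite{He15} and Streets~\cite{Str16}.

\begin{lem}\label{lem:energy}
  If a Calabi flow $\omega(t)$ in $\mathfrak{c}$ exists for all time,
  then $\Ca(\omega(t))\to e_0$.
\end{lem}
\begin{proof}
  Let $c=\lim\Ca(\omega(t))$. Along the flow $\mathcal{M}$ decreases at
  the rate $\Ca$, and the speed with respect to $d$ is $\Ca^{1/2}$. For
  any $\omega'\in\mathfrak{c}$, (F3) therefore gives
  \[ \int_0^t\Ca - C\leqslant
     \Big(C+\int_0^t\Ca^{1/2}\Big)\Ca(\omega')^{1/2}. \]
  Dividing by $t$ and letting $t\to\infty$ we get
  $c\leqslant\Ca(\omega')$.
\end{proof}

\subsection{A \L ojasiewicz inequality}
\begin{lem}\label{lem:Loj}
  Let $(J_0,\omega)$ be extremal. There are $\theta\in(0,1)$ and $C$
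  such that
  \[ |\Ca(J,\omega)-\Ca(J_0,\omega)|^\theta\leqslant
     C\Vert\D\s(J,\omega)\Vert_{C^1} \]
  for all K\"ahler structures $(J,\omega)$ with $J$ sufficiently close to
  $J_0$ in $C^K$.
\end{lem}
\begin{proof}
  The almost complex structures compatible with $\omega$ can be written
  as $J=J_0e^a$, where $a$ is symmetric and anticommutes with $J_0$. We
  identify $a$ with a complex symmetric tensor $a_{\bar j\bar k}$. For a
  real function $h$, let $Ph$ be the variation of $a$ at $a=0$ given by
  the Hamiltonian vector field of $h$. This is a constant multiple of
  $\D h$. We extend $\Ca$ to all compatible $J$ using the Hermitian
  scalar curvature. By Donaldson~\cite{Don97} the linearization of the
  Hermitian scalar curvature at $J_0$ is a multiple of $(J_0P)^*$, and
  the gradient of $\Ca$ at any integrable $J$ is a multiple of $\D\s$.

  Let $N_J$ be the Nijenhuis tensor, and consider
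  \[ F(a)=\Ca(J)+\Vert N_J\Vert_{H^1}^2+\Vert P^*a\Vert_{L^2}^2, \]
  where the last two norms are those of $(J_0,\omega)$. Then $a=0$ is a
  critical point, and the gradient of $F$ is a real analytic map
  $C^{4,\alpha}\to C^{0,\alpha}$ near $0$. We claim that its
  linearization, which is self-adjoint and of fourth order, is elliptic.
  The principal symbol at a covector $\xi\not=0$ is a sum of three
  squares, one for each term of $F$. If the second square vanishes on
  $a$, then $\xi_{\bar l}a_{\bar j\bar k}=\xi_{\bar j}a_{\bar l\bar k}$,
  so $a_{\bar j\bar k}=c\,\xi_{\bar j}\xi_{\bar k}$ with
  $c\in\mathbf{C}$. The symbols of $P$ and $J_0P$ span this complex
  line, so the vanishing of the other two squares gives $c=0$. We can
  therefore apply the \L ojasiewicz-Simon inequality~\cite{Sim83}, in
  the form given in~\cite{FM20} for analytic gradient maps whose
  linearization is Fredholm of index zero. For $a$ small in
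  $C^{4,\alpha}$ we get
  \[ |F(a)-F(0)|^\theta\leqslant
     C\Vert\mathrm{grad}\,F(a)\Vert_{C^{0,\alpha}}. \]
  If $J$ is integrable and $P^*a=0$, then the last two terms of $F$
  vanish together with their gradients, and the required inequality
  follows.

  Both sides of that inequality are invariant under symplectomorphisms,
  so it remains to arrange $P^*a=0$. A small function
  $h\in C^{6,\alpha}$ is the generating function of a symplectomorphism
  $f_h$ of class $C^{5,\alpha}$. The map $(h,J)\mapsto P^*a(f_h^*J)$ is
  $C^1$ from $C^{6,\alpha}\times C^K$ to
  $C^{2,\alpha}\cap(\ker P)^\perp$. Its derivative in $h$ at $(0,J_0)$
  is the elliptic operator $P^*P$, which is onto. We conclude by the
  implicit function theorem.
\end{proof}

\subsection{Stability and uniqueness of the limit}
\begin{prop}\label{prop:stable}
  Let $y$ be a minimizer, and suppose that $x_i\in\Obar$ converge to $y$
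  in $C^K$. For large $i$ the flow $x_i(t)$ is tame, and it converges
  modulo diffeomorphisms to a minimizer $x_i(\infty)$. Moreover
  $x_i(t_i)\to y$ for every sequence $t_i\in[1,\infty]$.
\end{prop}
\begin{proof}
  Since $y(1)$ is isomorphic to $y$, (F1) and (F2) give $x_i(1)\to y$.
  We can therefore assume that $x_i$ converges to $y=(J_0,\omega)$ in
  $C^\infty$, and prove the result for $t_i\in[0,\infty]$.

  We first check that the K\"ahler form of $x_i$ is cohomologous to
  $\omega$ for large $i$. Suppose that $x=f^*(J,\omega')\in\mathcal{O}$
  is near $y$. The norm on $H^2(M,\mathbf{R})$ given by the
  $\omega'$-harmonic forms depends only on $J$ and $\mathfrak{c}$, by
  the Hodge-Riemann relations. The map $f^*$ takes it to the
  corresponding norm for $x$, which is comparable to that for $y$. As
  $f^*$ preserves the integral lattice, there are only finitely many
  possibilities for $f^*\mathfrak{c}$. This proves our claim, and by
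  Moser's argument we can assume that $x_i=(J_i,\omega)$.

  After pulling back by the diffeomorphisms generated by a multiple of
  $\nabla\s$, the flow has the form $(J_i(t),\omega)$, and
  $\partial_tJ_i$ is a multiple of $\D\s$. Consider the maximal time
  interval on which $J_i(t)$ stays in a small $C^K$-ball around $J_0$,
  where Lemma~\ref{lem:Loj} and (F1) apply. By (F1) and (F2) all
  derivatives of the curvature are bounded on this interval,
  independently of $i$. Let $e=\Ca-e_0\geqslant0$ and
  $v=\Vert\D\s\Vert_{L^2}$. For any $\beta<1$ and any $j$, interpolation
  gives $\Vert\D\s\Vert_{C^j}\leqslant C_{j,\beta}v^\beta$, and so
  $e^\theta\leqslant Cv^\beta$. Choose $\beta$ so close to 1 that
  $\gamma=1-\theta(2-\beta)/\beta$ is positive. Then
  $e^{1-\gamma}\leqslant Cv^{2-\beta}$, so as long as $e>0$ we have
  \[ -\frac{d}{dt}e^\gamma=2\gamma e^{\gamma-1}v^2\geqslant cv^\beta. \]
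  If $e$ reaches zero, then $J_i(t)$ is constant from then on. In either
  case
  \[ \int\Vert\partial_tJ_i\Vert_{C^j}\,dt\leqslant
     C_j(\Ca(x_i)-e_0)^\gamma, \]
  and the right hand side tends to zero as $i\to\infty$. The norms are
  those of the evolving metric, but by induction on $j$ they are
  uniformly equivalent to fixed norms. So for large $i$ the flow never
  leaves the ball, it converges smoothly as $t\to\infty$, and
  $J_i(t)\to J_0$ as $i\to\infty$ uniformly in $t$. The limit
  $J_i(\infty)$ satisfies $\D\s=0$, so it has energy $e_0$ by
  Lemma~\ref{lem:Loj}.
\end{proof}

\begin{lem}\label{lem:compare}
  Suppose that $\omega_i,\omega_i'\in\mathfrak{c}$ are
  $\Lambda$-bounded, with uniform bounds on every derivative of the
  curvature, and that $d(\omega_i,\omega_i')$ is bounded. Then the
  metrics $\omega_i'$ and $\omega_i$ are uniformly equivalent, and
  $\Vert\omega_i'\Vert_{C^j(\omega_i)}$ is bounded for each $j$.
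\end{lem}
\begin{proof}
  We drop the index, and write $\omega'=\omega+\ddbar\phi$ as in (F3).
  Since $\Delta_\omega\phi\geqslant-m$, the Green's function of $\omega$
  gives an upper bound for $\phi$. That of $\omega'$ gives a lower
  bound. By the Chern-Lu inequality, for large $B$,
  \[ \Delta_{\omega'}(\log\mathrm{tr}_{\omega'}\omega-B\phi)\geqslant
     \mathrm{tr}_{\omega'}\omega-C. \]
  The maximum principle gives $\omega\leqslant C\omega'$, and by
  symmetry $\omega'\leqslant C\omega$. In holomorphic charts of a
  definite size for the two metrics, the identity map is now holomorphic
  and uniformly Lipschitz. The Cauchy estimates give the remaining
  bounds.
\end{proof}

\begin{prop}\label{prop:unique}
  \begin{enumerate}
  \item Any two minimizers are isomorphic.
  \item The set of metrics in $\mathfrak{c}$ with tame flow is open, and
    it is non-empty if and only if there is a minimizer. Every tame flow
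    in $\mathfrak{c}$ converges to the minimizer modulo diffeomorphisms.
  \item If $\mathfrak{c}$ contains a cscK metric, then every tame flow
    in $\mathfrak{c}$ converges in $C^\infty(M)$ to a cscK metric.
  \end{enumerate}
\end{prop}
\begin{proof}
  Let $y,y'$ be minimizers, and choose
  $\omega_i,\omega_i'\in\mathfrak{c}$ converging to them modulo
  diffeomorphisms. By Proposition~\ref{prop:stable}, for large $i$ their
  flows converge to minimizers $y_i,y_i'$, and $y_i\to y$, $y_i'\to y'$.
  For fixed $i$ the distance $d(\omega_i(t),\omega_i'(t))$ is bounded.
  By Lemma~\ref{lem:compare} we can pass to the limit in both flows,
  along a sequence of times, using the same diffeomorphisms. So $y_i$
  and $y_i'$ are represented by cohomologous extremal metrics on one
  complex manifold. They are isomorphic by (F4), and letting
  $i\to\infty$ proves (1).

  A tame flow has a subsequential limit by (F2), and this is a minimizer
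  by Lemma~\ref{lem:energy}. Now (2) follows from (1), (F1) and
  Proposition~\ref{prop:stable}.

  In (3) the flow stays at bounded distance from a fixed cscK metric. By
  Lemma~\ref{lem:compare} it is precompact in $C^\infty(M)$, and its
  limit points have zero energy. The distance from the flow to such a
  limit point is non-increasing, so there is only one.
\end{proof}

We can now show that a tame flow stays under control, even if it is
perturbed within its K\"ahler class infinitely many times.

\begin{prop}\label{prop:trap}
  Suppose that the flow of $\omega\in\mathfrak{c}$ is tame. There are
  $\Lambda$, $T\geqslant1$, $\tau>0$ and a set $\mathcal{N}$ of K\"ahler
  metrics in $\mathfrak{c}$, containing $\omega$, such that for every
  $\omega'\in\mathcal{N}$ the following hold.
  \begin{enumerate}
  \item The flow $\omega'(t)$ exists and is $\Lambda$-bounded on
    $[0,T]$.
  \item If $u$ is smooth and
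    $\Vert u\Vert_{C^{K+2}(\omega'(T))}\leqslant\tau$, then
    $\omega'(T)+\ddbar u\in\mathcal{N}$.
  \end{enumerate}
  If $\mathfrak{c}$ contains an extremal metric $\omega_*$, then we can
  arrange that each element of $\mathcal{N}\setminus\{\omega\}$ lies in
  a small $C^K$-ball around $\omega_*$, up to the action of
  $\Aut_0(M)$.
\end{prop}
\begin{proof}
  Let $y$ be the minimizer. Write $V_\sigma$ for the set of $x\in\Obar$
  which have a pullback at $C^K$-distance less than $\sigma$ from $y$.
  By (F1) and Propositions~\ref{prop:stable} and \ref{prop:unique},
  there are $\sigma_1,\Lambda$ such that the flow of $\omega$, and every
  flow starting in $V_{\sigma_1}$, is $\Lambda$-bounded for all time and
  converges to $y$. There is also a $\sigma<\sigma_1$ such that
  $x(1)\in V_{\sigma_1/2}$ for all $x\in V_\sigma$.

  We claim that if $x_i\in V_\sigma$ and $t_i\to\infty$, then
  $x_i(t_i)\to y$. It is enough to show this along a subsequence, so by
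  (F2) we can assume that $x_i(1)\to x'$, where $x'\in V_{\sigma_1}$.
  Since $x'(t)\to y$, (F1) and a diagonal argument give times
  $t_i'\leqslant t_i-1$ with $x_i(t_i')\to y$. The claim follows by
  applying Proposition~\ref{prop:stable} to this sequence.

  Let $\mathcal{N}$ consist of $\omega$ and of the metrics in
  $\mathfrak{c}$ which lie in $V_\sigma$. By the claim, for large $T$ we
  have $\omega'(T)\in V_{\sigma/2}$ for all $\omega'\in\mathcal{N}$.
  Then (2) holds for small $\tau$.

  Suppose now that $\omega_*\in\mathfrak{c}$ is extremal. Its flow is
  $g_t^*\omega_*$ with $g_t\in\Aut_0(M)$, so we can take $y=\omega_*$.
  Let $W_\sigma$ be the $C^K$-ball of radius $\sigma$ around $\omega_*$
  in $\mathfrak{c}$. If $\omega_i\in W_\sigma\cup\{\omega\}$ and
  $t_i\to\infty$, then $d(\omega_i(t_i),g_{t_i}^*\omega_*)$ is bounded.
  By Lemma~\ref{lem:compare} a subsequence of
  $(g_{t_i}^{-1})^*\omega_i(t_i)$ converges in $C^\infty(M)$. The limit
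  is extremal by the claim, so it is in the $\Aut_0(M)$-orbit of
  $\omega_*$. Hence for large $T$ the time $T$ flow maps
  $\mathcal{N}=\{\omega\}\cup\Aut_0(M)\cdot W_\sigma$ into
  $\Aut_0(M)\cdot W_{\sigma/2}$, and we can use this set instead.
\end{proof}

\section{The gluing theorem}\label{sec:gluing}

\subsection{Outline of the argument}
If $\omega(t)$ is a Calabi flow on $M$, then the glued metrics
$\omega(t)_\epsilon$ form an approximate solution on $\Bl_pM$. On a fixed
interval $[0,T]$ we correct it to a true solution by a potential $\phi$
of size $\epsilon^2$. We cannot expect to do this uniformly in $T$,
because when $M$ has automorphisms the flow on the blowup can drift along
their orbits. This drift is the parabolic form of the obstruction
in~\cite{AP09,APS11,Sze15}.

Instead we allow the solution on $M$ to change. We show that at time $T$
the function $\phi$ satisfies an estimate with a better weight than at
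time 0, so the part of $\phi$ near $E$ has become small. The remaining
part is a smooth function $u$ on $M$, and we start again with
$\omega(T)+\ddbar u$ in place of $\omega$. In this way the error term
does not grow. The changes to the metric on $M$ do accumulate, but they
are controlled by Proposition~\ref{prop:trap}. All estimates depend only
on bounds for the geometry of $M$, so it does not matter where the point
$p$ moves. The same uniformity in $p$ is important in
Sz\'ekelyhidi's treatment~\cite{Sze15} of semistable points.

\subsection{Limitations of the method}\label{sec:limits}
If several points are blown up at comparable scales, then they may
approach each other along the flow, and our model for the metric breaks
down. This is why in Theorem~\ref{thm:iterate} each exceptional divisor
is taken to be much smaller than the previous ones. Similarly, a center
of positive dimension could become singular in the limit. We also say
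nothing about initial metrics outside the open set given by
Proposition~\ref{prop:unique}(2), and we do not determine $q$ in
general.

\subsection{The glued metric}
Let $Y=\Bl_0\mathbf{C}^m$. The Burns-Simanca metric~\cite{LeB88,Sim91}
is a scalar flat K\"ahler metric on $Y$, given on
$\mathbf{C}^m\setminus\{0\}$ by
\[ \eta=\ddbar\big(|w|^2+\Psi(|w|^2)\big). \]
We scale it so that lines in the exceptional divisor have area 1. The
function $x\Psi'(x)$ is smooth on $[0,\infty)$, and
$(x\partial_x)^j\Psi=O(x^{2-m})$ as $x\to\infty$ for $j\geqslant1$. In
particular
\begin{equation}\label{eq:Psi}
  |(x\partial_x)^j\Psi|\leqslant C_j\text{ on }(0,\infty),\text{ for }
  j\geqslant1.
\end{equation}

If $(M,\omega)$ is $\Lambda$-bounded, then each point is the center of a
holomorphic chart onto the ball $B_2\subset\mathbf{C}^m$, in which the
matrix $g_{j\bar k}$ of the metric and its inverse are bounded in $C^{12}$
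by a constant depending only on $\Lambda$ and $m$ (see
Tian-Yau~\cite{TY90}). We call such charts \emph{adapted}, and we choose
one at each point. Along a $\Lambda$-bounded flow on $[0,T]$ we keep the
charts chosen at time 0. They satisfy the same bounds at later times,
with a constant depending also on $T$, and \eqref{eq:flow} bounds the
first two time derivatives of the metric. From now on constants depend
only on $m,\Lambda,T$ and the exponents in the norms, unless we say
otherwise.

Let $z$ be the adapted chart at $p$, and let
$h(z)=g_{j\bar k}(0)z^j\bar z^k$. Fix a cutoff function $\chi$ supported
in $B_1$ and equal to 1 on $B_{1/2}$. We define
\begin{equation}\label{eq:omegaeps}
  \omega_\epsilon=\omega+\ddbar b,\qquad
  b=\epsilon^2\chi(z)\big[\Psi(\epsilon^{-2}h)-\Psi(\epsilon^{-2})\big].
\end{equation}
Near $p$ the form $\ddbar(h+b)$ is a linear image of $\epsilon^2\eta$, so
$\omega_\epsilon$ extends smoothly to $\Bl_pM$, in the class
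$\pi^*[\omega]-\epsilon^2[E]$. We check in Lemma~\ref{lem:error} that it
is positive.

\subsection{Weighted spaces and the main estimate}\label{sec:statement}
Let $r=\max(\epsilon,|z|)$ where $|z|\leqslant1$, and $r=1$ elsewhere. We
cover $\Bl_pM$ by the following \emph{unit charts}, each of which has a
scale $\rho$ comparable to the values of $r$ on it.
\begin{itemize}
\item A fixed finite set of charts of $Y$ covering $\{|w|\leqslant2\}$,
  where $z=\epsilon w$. Here $\rho=\epsilon$.
\item The balls $|z-z_0|<|z_0|/2$ for
  $\epsilon\leqslant|z_0|\leqslant1/2$, with coordinate $z/\rho$, where
  $\rho=|z_0|$.
\item Balls of a fixed small radius in the adapted charts at points
  outside $\{|z|<1/2\}$. Here $\rho=1$.
\end{itemize}
A \emph{unit cylinder} is a product $Z=U\times I$ of a unit chart and an
interval $I\subset[0,T]$ of length $\rho^4$, with time coordinate
$t/\rho^4$. Fix $\alpha\in(0,1)$. For $\delta\in(0,1)$ and functions on
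$\Bl_pM\times[0,T]$ we define
\[ \begin{aligned}
  \Vert f\Vert_{\delta-4}&=\sup_Z\rho^{4-\delta}
     \Vert f\Vert_{C^{\alpha,\alpha/4}(Z)},\\
  [\phi]_\delta&=\sup_Z\rho^{-\delta}\inf_{c\in\mathbf{R}}
     \Vert\phi-c\Vert_{C^{4+\alpha,1+\alpha/4}(Z)},
\end{aligned} \]
using the parabolic H\"older norms in the rescaled coordinates. The same
notation is used for functions independent of $t$. Since $\delta>0$,
summing over dyadic scales shows that for $x_0\in E$
\begin{equation}\label{eq:osc}
  |\phi(x,t)-\phi(x_0,t)|\leqslant Cr(x)^\delta[\phi]_\delta,\qquad
  \mathrm{osc}_{\Bl_pM\times[0,T]}\,\phi\leqslant C[\phi]_\delta.
\end{equation}

The following result will be proved in Section~\ref{sec:nonlinear}.

\begin{thm}\label{thm:gluing}
  Given $\Lambda$ and $T\geqslant1$, there are constants
  $A,\epsilon_1,C_0,C_1,\ldots$ as follows. Let $\omega(t)$ be a
  $\Lambda$-bounded Calabi flow on $M\times[0,T]$, let $p\in M$ and
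  $\epsilon<\epsilon_1$. Let $\phi_0$ be a smooth function on $\Bl_pM$
  with $[\phi_0]_{1/2}\leqslant A\epsilon^2$.
  \begin{enumerate}
  \item The Calabi flow $\Omega(t)$ starting at
    $\omega(0)_\epsilon+\ddbar\phi_0$ exists on $[0,T]$, and
    $\Omega(t)=\omega(t)_\epsilon+\ddbar\phi$ with
    $[\phi]_{1/2}\leqslant C_0\epsilon^2$.
  \item There is a smooth function $u$ on $M$, with
    $\Vert u\Vert_{C^j(\omega(T))}\leqslant C_j\epsilon$ for all $j$,
    such that if $\omega'=\omega(T)+\ddbar u$ is $\Lambda$-bounded, then
    \[ \Omega(T)=\omega'_\epsilon+\ddbar\phi',\qquad
       [\phi']_{1/2}\leqslant A\epsilon^2. \]
    Here $\omega'_\epsilon$ and the seminorm are defined using any
    choice of adapted charts for $\omega'$.
  \end{enumerate}
\end{thm}

The point is that the constant $A$ in (2) is the same as in the
hypothesis.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Take $\Lambda,T,\tau,\mathcal{N}$ from Proposition~\ref{prop:trap},
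  and suppose that $\epsilon<\epsilon_1$ and
  $C_{K+2}\epsilon\leqslant\tau$. Start with $\omega_0=\omega$ and
  $\phi_0=0$. Applying Theorem~\ref{thm:gluing} repeatedly, we find that
  the flow $\Omega(t)$ of $\omega_\epsilon$ exists for all time, and
  \[ \Omega(kT)=(\omega_k)_\epsilon+\ddbar\phi_k,\qquad
     \omega_k\in\mathcal{N},\qquad[\phi_k]_{1/2}\leqslant A\epsilon^2. \]
  Indeed at each step $\omega_{k+1}=\omega_k(T)+\ddbar u$ lies in
  $\mathcal{N}$, so it is $\Lambda$-bounded. For $t\in[0,T]$, in any
  unit chart, the metrics $\rho^{-2}\Omega(kT+t)$ and
  $\rho^{-2}\omega_k(t)_\epsilon$ differ in $C^{2,\alpha}$ by at most
  $C\epsilon^2\rho^{-3/2}\leqslant C\epsilon^{1/2}$. By
  Lemma~\ref{lem:error} below, for small $\epsilon$ the curvature of
  $\Omega(t)$ is therefore at most $C\epsilon^{-2}$, and its diameter is
  at most $C$. So the flow is tame. By Proposition~\ref{prop:unique},
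  applied to $\Bl_pM$, it converges modulo diffeomorphisms to an
  extremal metric whose energy is the infimum over the class.

  To identify the limit, note that all derivatives of the curvature of
  the $\omega_k$ are bounded, by (F2) and the bounds for $u$. Along a
  subsequence $(M,J,\omega_k,p)$ converges modulo diffeomorphisms to
  some $(M',\omega_\infty,q)$, and the adapted charts $z_k$ at $p$
  converge to a holomorphic chart $z$ at $q$. After a modification which
  tends to zero, the diffeomorphisms equal $z_k^{-1}\circ z$ near $q$,
  and so they lift to the blowups. Under these lifts the complex
  structures converge to that of $\Bl_qM'$, and the metrics $\Omega(kT)$
  are uniformly positive and bounded in $C^{2,\alpha}$. The limit of the
  flow is thus a metric on $\Bl_qM'$. If $[\omega]$ contains an extremal
  metric, then by the last part of Proposition~\ref{prop:trap} we can
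  start this argument with diffeomorphisms in $\Aut_0(M)$. Then $M'=M$,
  and $q$ is a limit of points in the orbit of $p$.
\end{proof}

\subsection{The approximate solution}
We say that a function is $O(\epsilon^kr^l)$ if in each unit chart it is
bounded by $C\epsilon^k\rho^l$, together with as many derivatives as we
use. This is never more than four in space and one in time. For a
$(1,1)$-form we first multiply by $\rho^{-2}$.

\begin{lem}\label{lem:error}
  For small $\epsilon$, the forms $\rho^{-2}\omega(t)_\epsilon$ are
  uniformly positive in the unit charts, with bounded derivatives. The
  function
  \[ f=\s(\omega(t)_\epsilon)-\s(\omega(t))-\partial_tb \]
  is smooth on $\Bl_pM\times[0,T]$, and
  $\Vert f\Vert_{\delta-4}\leqslant C\epsilon^2$ for each
  $\delta\in(0,1)$.
\end{lem}
\begin{proof}
  Where $|z|\leqslant1/2$, write
  $\omega_\epsilon=\omega_h+\beta_1+\beta_2$, with
  \[ \omega_h=\ddbar h,\qquad\beta_1=\omega-\omega_h=O(r),\qquad
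     \beta_2=\ddbar b=O(\epsilon^2r^{-2}). \]
  The last estimate uses \eqref{eq:Psi}. The metric $\omega_h+\beta_2$
  is a linear image of $\epsilon^2\eta$, so the first statement holds
  where $r\leqslant r_1$, for a small fixed $r_1$. Where $r\geqslant
  r_1$ we have $b=O(\epsilon^2)$, again by \eqref{eq:Psi}. So there
  $\omega_\epsilon=\omega+O(\epsilon^2)$, and
  $\s(\omega_\epsilon)-\s(\omega)=O(\epsilon^2)$.

  Fix a large $R$. Where $R\epsilon\leqslant r\leqslant r_1$, both
  $\beta_1$ and $\beta_2$ are small compared to $\omega_h$. Since
  $\omega_h$ and $\omega_h+\beta_2$ are scalar flat,
  \[ \s(\omega_\epsilon)-\s(\omega)=\int_0^1\!\!\int_0^1
     \frac{\partial^2}{\partial\lambda_1\partial\lambda_2}
     \s(\omega_h+\lambda_1\beta_1+\lambda_2\beta_2)\,
     d\lambda_1d\lambda_2
     =O(r^{-2}\cdot r\cdot\epsilon^2r^{-2}). \]
  Where $r\leqslant R\epsilon$, comparing with $\omega_h+\beta_2$ gives
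  $\s(\omega_\epsilon)=O(\epsilon^{-1})$, while $\s(\omega)=O(1)$. So in
  all three regions
  $\s(\omega_\epsilon)-\s(\omega)=O(\epsilon^2r^{-3})$. Finally
  \[ \partial_tb=\epsilon^2\chi\,(x\Psi')(\epsilon^{-2}h)\,
     \frac{\partial_th}{h}=O(\epsilon^2). \]
  This is smooth across $E$, because $\partial_th/h$ is a smooth
  function on $\mathbf{P}^{m-1}$. Hence $f=O(\epsilon^2r^{-3})$, and the
  estimate follows as $r^{1-\delta}\leqslant1$.
\end{proof}

We also need to know how $\omega_\epsilon$ depends on the chart.

\begin{lem}\label{lem:charts}
  Suppose that two systems of charts satisfy the bounds of adapted
  charts for the same metric, with some constant $B$. Then the
  corresponding seminorms $[\,\cdot\,]_{1/2}$ are equivalent, and the
  corresponding functions $b,b'$ satisfy
  $[b-b']_{1/2}\leqslant C\epsilon^2$. The constants depend only on $B$
  and $m$.
\end{lem}
\begin{proof}
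  The transition maps are holomorphic, and they have bounded derivatives
  on balls of a definite size. The same is then true of the transition
  maps between unit charts, which gives the first statement. Near $p$
  the functions $h,h'$ are both of the form $\sum|F_j|^2$ with $F_j$
  holomorphic coordinates, and they agree to second order. So
  $l=\log(h'/h)$ is smooth on the blowup and $l=O(r)$. Where both cutoff
  functions equal 1 we have
  \[ b'-b=\epsilon^2\int_0^1l\cdot(x\Psi')
     (\epsilon^{-2}e^{\lambda l}h)\,d\lambda=O(\epsilon^2r), \]
  by \eqref{eq:Psi}. Elsewhere $r$ is bounded below, and $b,b'$ are
  $O(\epsilon^2)$.
\end{proof}

\subsection{The linearized flow}
Let us write
\[ \s(\omega(t)_\epsilon+\ddbar\phi)=\s(\omega(t)_\epsilon)-L\phi+Q(\phi),
   \qquad L\phi=\Delta^2\phi+\mathrm{Ric}^{j\bar k}\phi_{j\bar k}. \]
For a scalar flat metric the operator $L$ equals $\D^*\D$. We first prove
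a Liouville theorem on $(Y,\eta)$, where we let $r=\max(1,|w|)$.

\begin{lem}\label{lem:Liouville}
  Let $\delta\in(0,1)$. Suppose that $\partial_tu+\D^*\D u=0$ on
  $Y\times(-\infty,0]$, and that $|\nabla u|\leqslant Cr^{\delta-1}$ and
  $|\partial_tu|\leqslant Cr^{\delta-4}$. Then $u$ is constant.
\end{lem}
\begin{proof}
  Interior estimates at scale $r$ give
  $|\nabla^j\partial_t^ku|\leqslant C_{j,k}r^{\delta-j-4k}$ for
  $k\geqslant1$, uniformly in $t$. Let $v=\partial_t^ku$ with $k$ large,
  and $e(t)=\int_Yv^2$. Then $e$ is bounded, and we can integrate by
  parts to get
  \[ e'=-2\int_Y|\D v|^2\leqslant0,\qquad
     e''=4\int_Y(\partial_tv)^2\geqslant0. \]
  A bounded convex function on $(-\infty,0]$ is non-decreasing, so $e$
  is constant and $\partial_tv=0$. Thus $u$ is a polynomial in $t$.
  Since $\nabla u$ is bounded, it is independent of $t$. Then
  $\partial_tu$ is constant in space, and since it decays it is zero.

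  We are left with a solution of $\D^*\D u=0$ with $u=O(r^\delta)$. Such
  a function is constant by Arezzo-Pacard~\cite{AP06,AP09}, and we
  recall the reason. The indicial roots of the Euclidean $\Delta^2$ are
  the integers outside $(4-2m,0)$. After subtracting a constant we
  therefore have $u=O(r^{9/2-2m})$ if $m>2$, and
  $u=c\log r+O(r^{-1/2})$ if $m=2$. In the latter case integrating the
  equation over large balls shows that $c=0$. We can now integrate by
  parts to get $\D u=0$. So $\nabla^{1,0}u$ is a holomorphic vector
  field tending to zero at infinity, and it vanishes by Hartogs'
  theorem.
\end{proof}

The next proof uses a rescaling argument of a standard type. For the
elliptic version see for instance Biquard-Rollin~\cite{BR15}.

\begin{prop}\label{prop:linear}
  Let $\delta\in(0,1)$. For sufficiently small $\epsilon$, the solution
  of $\partial_t\phi+L\phi=F$ on $\Bl_pM\times[0,T]$ with
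  $\phi(0)=\phi_0$ satisfies
  \[ [\phi]_\delta\leqslant
     C\big([\phi_0]_\delta+\Vert F\Vert_{\delta-4}\big). \]
\end{prop}
\begin{proof}
  Since $\Vert L\phi_0\Vert_{\delta-4}\leqslant C[\phi_0]_\delta$, we
  can subtract $\phi_0$ and assume that $\phi_0=0$. The operator $L$
  annihilates constants, so the Schauder estimates on unit cylinders
  give
  \begin{equation}\label{eq:Schauder}
    [\phi]_\delta\leqslant C\big(\Vert F\Vert_{\delta-4}+N(\phi)\big),
    \qquad N(\phi)=\sup_Z\rho^{-\delta}\mathrm{osc}_Z\,\phi.
  \end{equation}
  It remains to show that $N(\phi)\leqslant C\Vert F\Vert_{\delta-4}$.
  If this fails, then there is a sequence of $\Lambda$-bounded flows,
  points $p_i$, parameters $\epsilon_i\to0$, and solutions with
  $N(\phi_i)=1$ and $\Vert F_i\Vert_{\delta-4}\to0$. Choose unit
  cylinders $Z_i$ of scale $\rho_i$ on which the oscillation of $\phi_i$
  is at least $\rho_i^\delta/2$. We extend $\phi_i$ and $F_i$ by zero to
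  $t<0$, so that the equation still holds weakly. By
  \eqref{eq:Schauder},
  \begin{equation}\label{eq:bounds}
    |\nabla^j\phi_i|\leqslant Cr^{\delta-j}\text{ for }1\leqslant
    j\leqslant4,\qquad|\partial_t\phi_i|\leqslant Cr^{\delta-4}.
  \end{equation}
  Note that $\delta-4>-2m$. So if a function satisfies
  \eqref{eq:bounds} on a punctured ball, with $r=|z|$, then these
  derivatives are integrable, and they are its distributional
  derivatives on the whole ball. After passing to a subsequence there
  are three cases.

  \emph{Case 1: $\rho_i$ is bounded below.} The flows converge modulo
  diffeomorphisms to a family of K\"ahler metrics, of class $C^{11}$ at
  least, on a compact manifold $M_\infty$, and $p_i\to p_\infty$. The
  $\phi_i$ are bounded by \eqref{eq:osc}, and away from $p_\infty$ they
  converge to a non-constant solution $u$ of $\partial_tu+Lu=0$ with
  $u(0)=0$. By the remark above the equation holds across $p_\infty$.
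  Pairing with solutions of the adjoint equation shows that $u=0$, a
  contradiction.

  In the other two cases we rescale the metric by $\rho_i^{-2}$ and time
  by $\rho_i^{-4}$, placing the top of $Z_i$ at time 0. We consider
  $\rho_i^{-\delta}(\phi_i-c_i)$, where $c_i$ is a value of $\phi_i$ on
  $Z_i$. A subsequence converges locally uniformly to a non-constant
  function $u$, defined for all $t\leqslant0$, which satisfies the
  bounds \eqref{eq:bounds}. Since $\rho_i\to0$, the limiting metric is
  independent of time.

  \emph{Case 2: $\rho_i\to0$ and $\rho_i/\epsilon_i\to\infty$.} The
  limit solves $\partial_tu+\Delta^2u=0$ for a flat metric on
  $\mathbf{C}^m\setminus\{0\}$, and hence on $\mathbf{C}^m$. Its
  oscillation on $B_R\times[-R^4,0]$ is at most $CR^\delta$. Since
  $\delta<1$, the interior estimates with $R\to\infty$ show that $u$ is
  constant, a contradiction.

  \emph{Case 3: $\rho_i/\epsilon_i$ is bounded.} After a linear change
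  of coordinates and a scaling, $u$ satisfies the hypotheses of
  Lemma~\ref{lem:Liouville}. This is again a contradiction.
\end{proof}

\subsection{The non-linear flow}\label{sec:nonlinear}
We have $\partial_t\omega(t)_\epsilon=\ddbar(\s(\omega(t))+\partial_tb)$.
So $\omega(t)_\epsilon+\ddbar\phi$ is a Calabi flow provided that
\begin{equation}\label{eq:nonlinear}
  \partial_t\phi+L\phi=f+Q(\phi),
\end{equation}
with $f$ as in Lemma~\ref{lem:error}. On a unit cylinder the rescaled
metric is perturbed by the potential $\rho^{-2}\phi$, which has size
$\rho^{-3/2}[\phi]_{1/2}$ modulo constants, and the scalar curvature
scales by $\rho^{-2}$. It follows that if $\epsilon^{-3/2}[\phi]_{1/2}$
and $\epsilon^{-3/2}[\psi]_{1/2}$ are small, then the H\"older norm of
$Q(\phi)-Q(\psi)$ on the cylinder is at most
\[ C\rho^{-5}([\phi]_{1/2}+[\psi]_{1/2})[\phi-\psi]_{1/2}. \]
Since $\rho\geqslant\epsilon$, for $\delta\in(0,1)$ we obtain
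\begin{equation}\label{eq:Q}
  \Vert Q(\phi)-Q(\psi)\Vert_{\delta-4}\leqslant C\epsilon^{-1-\delta}
  ([\phi]_{1/2}+[\psi]_{1/2})[\phi-\psi]_{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
  We use two parameters $A\geqslant1$ and $\kappa\in(0,1/4)$, which are
  fixed at the end. The constants $C,C',C''$ below do not depend on
  them, and $\epsilon$ is taken to be small depending on both.

  \emph{Existence.} Given $\psi$ with $\psi(0)=\phi_0$, let $S(\psi)$
  solve $\partial_t\phi+L\phi=f+Q(\psi)$ with initial value $\phi_0$. We
  use Proposition~\ref{prop:linear}, Lemma~\ref{lem:error} and
  \eqref{eq:Q} with $\delta=1/2$. They show that for a suitable $C'$ the
  map $S$ preserves the set
  \[ \{\psi\,:\,\psi(0)=\phi_0,\ [\psi]_{1/2}\leqslant
     C'A\epsilon^2\}, \]
  and that its Lipschitz constant there is at most
  $CA\epsilon^{1/2}<1/2$. The fixed point $\phi$ solves
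  \eqref{eq:nonlinear}, and it is smooth by parabolic regularity. This
  proves (1).

  \emph{Improving the weight.} Let $c$ be the value of $\phi(T)$ at a
  point of $E$, and let $\psi=t(\phi-c)/T$. Then $\psi(0)=0$, and
  \[ \partial_t\psi+L\psi=\frac tT\big(f+Q(\phi)\big)+\frac1T(\phi-c). \]
  We estimate the right hand side with $\delta=3/4$. By
  Lemma~\ref{lem:error}, \eqref{eq:Q} and \eqref{eq:osc}, the norms
  $\Vert\cdot\Vert_{\delta-4}$ of $f$, $Q(\phi)$ and $\phi-c$ are at
  most $C\epsilon^2$, $CA^2\epsilon^{9/4}$ and $CA\epsilon^2$
  respectively. Since $\psi(T)=\phi(T)-c$,
  Proposition~\ref{prop:linear} gives
  \begin{equation}\label{eq:improved}
    [\phi(T)]_{3/4}\leqslant CA\epsilon^2.
  \end{equation}

  \emph{Changing the metric on $M$.} Write $\phi(T)-c=u+v$, where
  \[ v=\chi(z/\kappa)(\phi(T)-c). \]
  By \eqref{eq:osc} and \eqref{eq:improved}, the $C^{4,\alpha}$-norm of
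  $v$ on a unit chart is at most $CA\epsilon^2\rho^{3/4}$, and it is
  zero unless $\rho\leqslant C\kappa$. So
  \begin{equation}\label{eq:v}
    [v]_{1/2}\leqslant C\kappa^{1/4}A\epsilon^2.
  \end{equation}
  The function $u$ vanishes where $|z|\leqslant\kappa/2$, so it is a
  smooth function on $M$, and $|u|\leqslant CA\epsilon^2$. To bound its
  derivatives, work in a small ball in an adapted chart, in the region
  $r\geqslant\kappa/4$. Choose local potentials $\Phi$ for $\omega(t)$
  with $\partial_t\Phi=\s(\ddbar\Phi)$. Then $\Phi+b+\phi-c$ solves the
  same equation. Both solutions are uniformly parabolic and bounded in
  $C^{4+\alpha,1+\alpha/4}$. By interior regularity all of their
  derivatives at time $T$ are bounded independently of $\epsilon$, and
  those of $b$ are as well. So $u$ is bounded in each $C^j(\omega(T))$,
  and interpolation gives
  $\Vert u\Vert_{C^j}\leqslant C_j\epsilon$, with $C_j$ depending also
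  on $A$ and $\kappa$.

  The metric $\omega'=\omega(T)+\ddbar u$ agrees with $\omega(T)$ near
  $p$. If we form $\omega'_\epsilon$ using the original chart, we
  therefore have
  \[ \Omega(T)=\omega'_\epsilon+\ddbar v. \]
  For small $\epsilon$ the original charts satisfy the bounds of adapted
  charts for $\omega'$, with a constant depending only on $m,\Lambda,T$.
  If $\omega'$ is $\Lambda$-bounded, then by Lemma~\ref{lem:charts} and
  \eqref{eq:v} we can pass to its own adapted charts, and we obtain
  $\Omega(T)=\omega'_\epsilon+\ddbar\phi'$ with
  \[ [\phi']_{1/2}\leqslant C''(\kappa^{1/4}A+1)\epsilon^2. \]
  We can assume that $C''\geqslant1$. Choosing $A=2C''$ and
  $\kappa=(2C'')^{-4}$, the right hand side equals $A\epsilon^2$. This
  proves (2).
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Iterated blowups and surfaces}
By Proposition~\ref{prop:unique}(2), in order to prove
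Theorem~\ref{thm:iterate} we only need to find one tame flow on $X$.

\begin{proof}[Proof of Theorem~\ref{thm:iterate}]
  Suppose that $X=M_N\to\cdots\to M_0$ is a sequence of point blowups,
  and that $M_0$ has a metric $\omega$ with tame flow. Applying
  Theorem~\ref{thm:main} $N$ times we get a tame flow on $X$ in the
  class
  \[ [\omega]-\epsilon_1^2[E_1]-\ldots-\epsilon_N^2[E_N], \]
  whenever each $\epsilon_j$ is sufficiently small depending on the
  previous ones. Here all classes are pulled back to $X$. Since the flow
  of an extremal metric is tame, this proves (1). It also reduces (2) to
  the case of a minimal surface.

  By the classification of surfaces, a minimal K\"ahler surface is
  $\mathbf{P}^2$, or is a ruled surface $\mathbf{P}(V)$ with $V$ a rank
  two bundle over a curve, or has semi-ample canonical bundle. In the
  last case there is a cscK metric by Jian-Shi-Song~\cite{JSS19}. If $V$
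  is polystable, then each K\"ahler class on $\mathbf{P}(V)$ contains a
  locally symmetric cscK metric, by the Narasimhan-Seshadri theorem. If
  $V$ is a sum of two line bundles, then the classes in which the fibers
  are sufficiently small contain extremal metrics, whose scalar
  curvature is an affine function of the moment map for the circle
  action on the fibers (see~\cite{Cal82,ACGT08}).

  In the remaining case there is a non-split extension
  \[ 0\to V_1\to V\to V_2\to0,\qquad\deg V_1\geqslant\deg V_2. \]
  Fix a rational class $\mathfrak{c}$ with small fibers. Scaling the
  extension class gives a smooth test-configuration for
  $(\mathbf{P}(V),\mathfrak{c})$ with central fiber
  $\mathbf{P}(V_1\oplus V_2)$. Let $y$ be the extremal structure on the
  central fiber described above. It extends to a smooth family of
  K\"ahler metrics in $\mathfrak{c}$ on the nearby fibers, so
  $y\in\Obar$. By Proposition~\ref{prop:unique}(2) it is enough to show
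  that $y$ is a minimizer. If $\deg V_1=\deg V_2$ this is clear, since
  $\Ca(y)=0$. Otherwise the Futaki invariant of the test-configuration
  is negative, because it is a positive multiple of
  $\deg V_2-\deg V_1$ (see Ross-Thomas~\cite{RT06} and Della
  Vedova-Zuddas~\cite{DZ12}). Let $H$ be the Hamiltonian of the circle
  action on $y$, with mean zero. Donaldson's lower bound~\cite{Don05}
  for the Calabi energy in terms of a destabilizing test-configuration
  reads
  \[ e_0^{1/2}\geqslant
     \frac{\big|\int H(\s(y)-\overline{\s})\big|}{\Vert H\Vert_{L^2}}. \]
  Since $\s(y)-\overline{\s}$ is a multiple of $H$, the right hand side
  is $\Ca(y)^{1/2}$. So $y$ is a minimizer.
\end{proof}

\subsection{Blowups of cscK manifolds}
Suppose finally that $\omega$ is cscK and $m>2$. Let $G$ be its group of
Hamiltonian isometries, $G^c$ the complexification, and $\mu$ the moment
map with mean zero. Sz\'ekelyhidi~\cite{Sze15} showed that for given $p$
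and sufficiently small $\epsilon$, the class
$\pi^*[\omega]-\epsilon^2[E]$ contains a cscK metric if and only if
$\mu+\epsilon\Delta\mu$ has a zero on the orbit $G^c\cdot p$. The flow
finds this metric whenever it exists, although the zero may be far from
$p$.

\begin{cor}
  In this setting, for sufficiently small $\epsilon$, the Calabi flow
  starting at $\omega_\epsilon$ converges in $C^\infty(\Bl_pM)$ to a
  cscK metric if and only if $\mu+\epsilon\Delta\mu$ has a zero on
  $G^c\cdot p$.
\end{cor}
\begin{proof}
  The flow is tame by Theorem~\ref{thm:main}. By
  Proposition~\ref{prop:unique}(3) it converges to a cscK metric exactly
  when its class contains one.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACGT08} V.~Apostolov, D.~Calderbank, P.~Gauduchon and
  C.~T{\o}nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry
  III. Extremal metrics and stability}, Invent. Math. 173 (2008).
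\bibitem{AP06} C.~Arezzo and F.~Pacard, \emph{Blowing up and
  desingularizing constant scalar curvature K\"ahler manifolds}, Acta
  Math. 196 (2006).
\bibitem{AP09} C.~Arezzo and F.~Pacard, \emph{Blowing up K\"ahler
  manifolds with constant scalar curvature II}, Ann. of Math. 170
  (2009).
\bibitem{APS11} C.~Arezzo, F.~Pacard and M.~Singer, \emph{Extremal
  metrics on blowups}, Duke Math. J. 157 (2011).
\bibitem{BB17} R.~Berman and B.~Berndtsson, \emph{Convexity of the
  K-energy on the space of K\"ahler metrics and uniqueness of extremal
  metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem{BDL17} R.~Berman, T.~Darvas and C.~H.~Lu, \emph{Convexity of
  the extended K-energy and the large time behavior of the weak Calabi
  flow}, Geom. Topol. 21 (2017).
\bibitem{BR15} O.~Biquard and Y.~Rollin, \emph{Smoothing singular
  constant scalar curvature K\"ahler surfaces and minimal Lagrangians},
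  Adv. Math. 285 (2015).
\bibitem{Cal82} E.~Calabi, \emph{Extremal K\"ahler metrics}, Seminar on
  Differential Geometry, Ann. of Math. Stud. 102 (1982).
\bibitem{CC02} E.~Calabi and X.~X.~Chen, \emph{The space of K\"ahler
  metrics II}, J. Differential Geom. 61 (2002).
\bibitem{Che09} X.~X.~Chen, \emph{Space of K\"ahler metrics III. On the
  lower bound of the Calabi energy and geodesic distance}, Invent. Math.
  175 (2009).
\bibitem{CH08} X.~X.~Chen and W.~He, \emph{On the Calabi flow}, Amer. J.
  Math. 130 (2008).
\bibitem{CH10} X.~X.~Chen and W.~He, \emph{The Calabi flow on toric Fano
  surfaces}, Math. Res. Lett. 17 (2010).
\bibitem{CS14} X.~X.~Chen and S.~Sun, \emph{Calabi flow, geodesic rays,
  and uniqueness of constant scalar curvature K\"ahler metrics}, Ann. of
  Math. 180 (2014).
\bibitem{CSW18} X.~X.~Chen, S.~Sun and B.~Wang, \emph{K\"ahler-Ricci
  flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol. 22
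  (2018).
\bibitem{Chr91} P.~Chru\'sciel, \emph{Semi-global existence and
  convergence of solutions of the Robinson-Trautman (2-dimensional
  Calabi) equation}, Comm. Math. Phys. 137 (1991).
\bibitem{Dar15} T.~Darvas, \emph{The Mabuchi geometry of finite energy
  classes}, Adv. Math. 285 (2015).
\bibitem{DZ12} A.~Della Vedova and F.~Zuddas, \emph{Scalar curvature and
  asymptotic Chow stability of projective bundles and blowups}, Trans.
  Amer. Math. Soc. 364 (2012).
\bibitem{DS21} R.~Dervan and L.~M.~Sektnan, \emph{Extremal K\"ahler
  metrics on blowups}, arXiv:2110.13579.
\bibitem{Don97} S.~K.~Donaldson, \emph{Remarks on gauge theory, complex
  geometry and 4-manifold topology}, Fields Medallists' Lectures, World
  Scientific (1997).
\bibitem{Don04} S.~K.~Donaldson, \emph{Conjectures in K\"ahler geometry},
  Strings and Geometry, Clay Math. Proc. 3 (2004).
\bibitem{Don05} S.~K.~Donaldson, \emph{Lower bounds on the Calabi
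  functional}, J. Differential Geom. 70 (2005).
\bibitem{FM20} P.~Feehan and M.~Maridakis, \emph{\L ojasiewicz-Simon
  gradient inequalities for analytic and Morse-Bott functions on Banach
  spaces}, J. Reine Angew. Math. 765 (2020).
\bibitem{He15} W.~He, \emph{On the convergence of the Calabi flow},
  Proc. Amer. Math. Soc. 143 (2015).
\bibitem{HZ12} H.~Huang and K.~Zheng, \emph{Stability of the Calabi flow
  near an extremal metric}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 11
  (2012).
\bibitem{JSS19} W.~Jian, Y.~Shi and J.~Song, \emph{A remark on constant
  scalar curvature K\"ahler metrics on minimal models}, Proc. Amer. Math.
  Soc. 147 (2019).
\bibitem{LeB88} C.~LeBrun, \emph{Counter-examples to the generalized
  positive action conjecture}, Comm. Math. Phys. 118 (1988).
\bibitem{Lev85} M.~Levine, \emph{A remark on extremal K\"ahler metrics},
  J. Differential Geom. 21 (1985).
\bibitem{OAI26} OpenAI, \emph{A finite-time singularity of Calabi flow
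  on projective space}, preprint (2026), github.com/openai/math.
\bibitem{RT06} J.~Ross and R.~Thomas, \emph{An obstruction to the
  existence of constant scalar curvature K\"ahler metrics}, J.
  Differential Geom. 72 (2006).
\bibitem{Shu09} Y.~Shu, \emph{Compact complex surfaces and constant
  scalar curvature K\"ahler metrics}, Geom. Dedicata 138 (2009).
\bibitem{Sim91} S.~Simanca, \emph{K\"ahler metrics of constant scalar
  curvature on bundles over $CP_{n-1}$}, Math. Ann. 291 (1991).
\bibitem{Sim83} L.~Simon, \emph{Asymptotics for a class of non-linear
  evolution equations, with applications to geometric problems}, Ann. of
  Math. 118 (1983).
\bibitem{Str13} J.~Streets, \emph{The long time behavior of fourth order
  curvature flows}, Calc. Var. Partial Differential Equations 46 (2013).
\bibitem{Str16} J.~Streets, \emph{The consistency and convergence of
  K-energy minimizing movements}, Trans. Amer. Math. Soc. 368 (2016).
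\bibitem{Sze12} G.~Sz\'ekelyhidi, \emph{On blowing up extremal K\"ahler
  manifolds}, Duke Math. J. 161 (2012).
\bibitem{Sze15} G.~Sz\'ekelyhidi, \emph{Blowing up extremal K\"ahler
  manifolds II}, Invent. Math. 200 (2015).
\bibitem{TY90} G.~Tian and S.-T.~Yau, \emph{Complete K\"ahler manifolds
  with zero Ricci curvature I}, J. Amer. Math. Soc. 3 (1990).
\bibitem{TW07} V.~Tosatti and B.~Weinkove, \emph{The Calabi flow with
  small initial energy}, Math. Res. Lett. 14 (2007).
\end{thebibliography}

\end{document}
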